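\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

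\title[Scattering on center-stable manifolds]{Center-stable manifolds and scattering to solitary waves for the supercritical \MakeLowercase{g}K\MakeLowercase{d}V equations in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the supercritical gKdV equations, for every real power $p>5$, in the scaling-critical Sobolev space. Near a sum of $N$ separating solitary waves with distinct speeds and an outgoing wave of arbitrary size, we construct a center-stable manifold of codimension $N$. Every solution on it is global forward in time and converges to a sum of $N$ solitary waves and an Airy wave. Solutions off it leave at an exponential rate. The set of all data with such asymptotics is an immersed submanifold of codimension $N$, and every choice of distinct speeds and radiation occurs. In particular, the center-stable, center-unstable and center manifolds of Jin, Lin and Zeng extend to the critical space, are $C^\infty$, and consist of solutions that scatter to a solitary wave in $H^1$.
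\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{gkdv}
u_t+(u_{xx}+f(u))_x=0,\qquad f(u)=|u|^{p-1}u\ \text{ or }\ f(u)=|u|^p,\qquad p>5 .
\end{equation}
The two choices of $f$ cover $u^k$ for all integers $k>5$. The equation is invariant under translations, under $(t,x)\mapsto(-t,-x)$, and under the scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda^3t,\lambda x)$. The scaling preserves the norms of
\[
X=\dot H^{s}(\R)\subset L^q(\R),\qquad s=\frac12-\frac2{p-1}\in\Big(0,\frac12\Big),\qquad q=\frac{p-1}2>2 .
\]
Local well-posedness in $X$ is due to Kenig, Ponce and Vega \cite{KPV} for integer powers; see also \cite{FP,St} and Lemma \ref{L:lwp}. We write $W(t)=e^{-t\p_x^3}$ for the Airy group. The solitary waves are $\iota Q_c(x-ct-y)$, where
\[
Q_c(x)=\Big(\frac{(p+1)c}{2}\sech^2\Big(\frac{p-1}2\sqrt c\,x\Big)\Big)^{\frac1{p-1}},\qquad c>0 .
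\]
Here and below a sign $\iota$ is $\pm1$ if $f$ is odd and $+1$ if $f$ is even.

For subcritical powers, asymptotic stability in exponentially weighted spaces goes back to Pego and Weinstein \cite{PW94}. For the quartic equation, Tao \cite{Tao} proved that the radiation scatters, and Koch and Marzuola \cite{KM} did so for perturbations in the critical space.

For $p=5$, Martel, Merle, Nakanishi and Rapha\"el \cite{MMNR} constructed a threshold manifold near the soliton. The recent preprints \cite{ZLL,A1} classify the $L^2$ solutions with mass up to, and slightly above, that of the soliton.

For $p>5$ the solitary waves are unstable \cite{BSS}. Combet \cite{Com1} classified the solutions converging to one of them. Pure multi-solitons, which carry no radiation, were constructed by C\^ote, Martel and Merle \cite{CMM} and classified in \cite{Com2}. Scattering to zero under mass--energy conditions below the ground state is studied in \cite{A2}. For $f=u^k$, Jin, Lin and Zeng \cite{JLZ} constructed center-stable, center-unstable and center manifolds of the soliton family in $H^1$. These are $C^m$ in neighborhoods depending on $m$, and the soliton is orbitally stable on them in the appropriate time directions. By Martel and Merle \cite{MM}, solutions that stay close converge to a soliton in a region $x>c_0t/10$. This gives no information on the radiation, which leaves that region.

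Two questions remain: whether solutions on the center-stable manifold resolve into a soliton and a free wave on the whole line, and what the set of all solutions that resolve into solitons looks like. We answer the first, and we answer the second when the speeds are distinct. We work in $X$, where neither the mass nor the energy is defined.

Fix $N\ge1$, speeds $0<c_1^0<\dots<c_N^0$ and signs $\iota_j$, and put
\[
R_y=\sum_{j=1}^N\iota_jQ_{c_j^0}(\cdot-y_j),\qquad y\in\R^N .
\]
Let $\CM_N$ be the set of all sums of $N$ solitary wave profiles, with arbitrary speeds, centers and signs. Let $\dist(u)$ be the distance from $u$ to $\CM_N$ in $L^q$. In \eqref{star} we define a norm $\|\cdot\|_*$ on $X$ such that
\begin{equation}\label{starprop}
\|g\|_*\lesssim\|g\|_X,\qquad \|W(t)g\|_*\ \text{decreases to }0\text{ as }t\to+\infty,\qquad\text{for every }g\in X .
\end{equation}
With a constant $\nu>0$ fixed in Section \ref{S:coord}, consider the open subset of $X$
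\[
\CU_\delta=\{R_y+z_0:\ y_1>0,\ \ y_{j+1}-y_j>\nu^{-1}\log(1/\delta),\ \ \|z_0\|_*<\delta\}.
\]
It allows every perturbation that is small in $X$, and also large outgoing radiation. We say that a solution \emph{scatters to $N$ solitary waves} if
\begin{equation}\label{resolve}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^N\iota_jQ_{c_j^+}(\cdot-x_j(t))-W(t)g\Big\|_X=0,\qquad \lim_{t\to+\infty}\frac{x_j(t)}t=c_j^+,
\end{equation}
for some $g\in X$, speeds $0<c_1^+<\dots<c_N^+$, signs $\iota_j$ and functions $x_j$. Call an integer $m\ge1$ \emph{admissible} if $m<p-3$ or if $f$ is a polynomial. Let $V_j$ be the unstable eigenfunction of the $j$-th wave (Lemma \ref{L:PW}).

\begin{theorem}\label{T:main}
There are $\delta_0,\ep_0,C>0$ with the following properties. Let $\CW^{cs}$ be the set of $u_0\in\CU_{\delta_0}$ whose solution satisfies $\dist(u(t))\le\ep_0$ throughout its forward lifespan.
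\begin{enumerate}
\item \emph{(Smoothness.)} $\CW^{cs}$ is a relatively closed submanifold of $\CU_{\delta_0}$ of codimension $N$. It is $C^m$ for every admissible $m$. In particular it is always $C^2$, and it is $C^\infty$ for $f=u^k$.
\item \emph{(Scattering.)} If $u_0=R_y+z_0\in\CW^{cs}\cap\CU_\delta$ with $\delta\le\delta_0$, then $u$ exists for all $t\ge0$ and satisfies \eqref{resolve}, with
\[
|c^+-c^0|+\sup_{t\ge0}\|u(t)-R_{x(t)}-W(t)z_0\|_X\le C\delta .
\]
If also $u_0\in H^1$, then $g\in H^1$ and the convergence in \eqref{resolve} holds in $H^1$.
\item \emph{(Graph property and exit.)} If $u_0=R_y+z_0\in\CU_\delta$ with $\delta\le\delta_0/C$, there is exactly one $\alpha\in\R^N$ with $|\alpha|\le C\delta$ and $u_0+\sum_j\alpha_jV_j(\cdot-y_j)\in\CW^{cs}$. If $\alpha\neq0$, the solution with datum $u_0$ has $\dist(u(t))>\ep_0$ at some time $0\le t\le C\log(1/|\alpha|)$.
\end{enumerate}
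\end{theorem}

The case $N=1$ strengthens the main result of \cite{JLZ} as follows.

\begin{corollary}\label{C:one}
In a neighborhood of fixed radius in $X$ of $\CM=\{Q_c(\cdot-y):c>0,\ y\in\R\}$, the data whose solutions stay close to $\CM$ for $t\ge0$, for $t\le0$, or for all $t$ form submanifolds $\CW^{cs}$, $\CW^{cu}$, $\CW^{c}$ of codimensions $1$, $1$, $2$. They are $C^m$ for every admissible $m$. Solutions on them scatter to a solitary wave in the corresponding time directions, and do so in $H^1$ if the datum is in $H^1$. For $f=u^k$, these manifolds coincide with those of \cite{JLZ} in an $H^1$ neighborhood of $\CM$.
\end{corollary}

The second theorem has no smallness assumption.

\begin{theorem}\label{T:global}
Let $N\ge1$.
\begin{enumerate}
\item The set $\CW_N$ of all $u_0\in X$ whose solution scatters to $N$ solitary waves is an injectively immersed submanifold of codimension $N$. More precisely, it is a countable union of embedded submanifolds of codimension $N$, of class $C^m$ for every admissible $m$, any two of which coincide near each common point. In particular $\CW_N$ is meagre.
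\item For all speeds $0<c_1^+<\dots<c_N^+$, all signs and every $g\in X$, there is a solution on some interval $[t_0,\infty)$ satisfying \eqref{resolve}. It can be taken in $H^1$ if $g\in H^1$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not determine what a solution does after the exit in Theorem \ref{T:main}(3). For $N=1$ one expects scattering to zero on one side of $\CW^{cs}$ and blow-up on the other. Neither is proved here, and for this reason we do not claim that $\CW_N$ is embedded. We also do not treat equal limiting speeds.
\end{remark}

We now sketch the proof. The stability argument of \cite{JLZ} rests on the conservation laws, so in $X$ it has to be replaced by global dispersive estimates. The main obstacle is at low frequencies. The arguments of \cite{Tao,KM}, where the critical index is negative, use that the radiation seen by the soliton is square integrable in time. This fails when $s>0$. For example, $(1+x^2)^{-\beta/2}$ belongs to $X$ for $1/q<\beta<1/2$, and its Airy evolution has size $t^{-\beta}$ along $x=t$. The usual quadratic bound on the derivative of the speed is then not integrable.

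We therefore let each soliton ride on a constant background $b$, which becomes a third modulation parameter. Only the variation of the radiation across the soliton remains, and this is square integrable. The speed is controlled through an adiabatic invariant $J(c,b)$. Such invariants are known at a formal level in Whitham theory \cite{MAFEH}.

To estimate the remainder we split it into a nearly free wave and $N$ wakes, each lying in an exponentially weighted space of Pego and Weinstein \cite{PW94}. For one KdV soliton, a splitting of this kind appears in Mizumachi and Tzvetkov \cite{MT}. The spectral gap comes from the virial identity of Martel \cite{Ma}. As in \cite{KM}, the parameters solve differential equations in place of orthogonality conditions. Existence follows from a shooting argument as in \cite{CMM}. Smoothness is obtained by expanding the difference of two trapped solutions up to the time at which they separate.

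Center-stable manifolds with scattering were constructed for Schr\"odinger equations by Schlag \cite{Sc} and Krieger and Schlag \cite{KS}, and in the critical space by Beceanu \cite{Be}. Manifolds with large radiation appear for wave equations in \cite{KNS,JLSX}. Multi-soliton versions are due to Chen and Jendrej \cite{CJ} for the Klein--Gordon equation and to Chen and Moutinho \cite{ChM} for the one-dimensional Schr\"odinger equation. For the quartic and quintic gKdV equations, C\^ote \cite{Co} constructed solutions with prescribed solitons and sufficiently regular, decaying radiation.

Section \ref{S:coord} introduces the coordinates and Section \ref{S:lin} contains the linear estimates. We construct the manifold in Section \ref{S:con} and prove its smoothness in Section \ref{S:smooth}. Section \ref{S:dyn} treats the asymptotic behavior and completes the proofs.

\medskip
\noindent{\bf Notation.} We write $\la u,w\ra=\int uw\,dx$ and $\Delta_hw=w(\cdot+h)-w$, the shift being in $x$. Constants may depend on $f$, $N$ and $c^0$. They do not depend on the time interval, the centers or $\|z_0\|_X$, unless we say so.

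\section{A coordinate system near the solitary waves}\label{S:coord}

\subsection{Linear decomposition and waves on a constant background}
In this subsection we consider the $j$-th wave and omit the index $j$. Put
\[
\CQ=\iota Q_{c^0},\qquad L=-\p_x^2+c^0-f'(\CQ),\qquad A=\p_xL .
\]
The kernel of $L$ in $L^2$ is spanned by $\CQ'$. We use the following result of Pego and Weinstein \cite{PW92}; see also \cite{Com1} and \cite[Lemma 2.1]{JLZ}.

\begin{lemma}\label{L:PW}
On $L^2$ the operator $A$ has exactly one eigenvalue $\lambda$ with positive real part. It is real and algebraically simple. There are smooth real functions $V,Z$, exponentially decaying with their derivatives, such that $AV=\lambda V$, $A^*Z=\lambda Z$ and $\la V,Z\ra=1$.
\end{lemma}

Set $\lambda_0=\min_j\lambda_j$ and $\sigma=\frac13\min\{c_1^0,c_2^0-c_1^0,\dots,c_N^0-c_{N-1}^0\}$. Fix $\nu>0$ so small that $16\nu^2\le\sigma$ and all $V_j,Z_j$ and their derivatives are $O(\omega^4)$, where
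\[
\omega(x)=e^{-\nu|x|}.
\]

The operator $L$ is an isomorphism from the even $C^2$ functions that are $O(\omega^4)$ with two derivatives onto the even continuous functions that are $O(\omega^4)$. Since $f\in C^5$, the implicit function theorem gives a $C^3$ family $\CQ_{c,b}$ in the first space, for $(c,b)$ near $(c^0,0)$, with
\begin{equation}\label{profile}
\CQ_{c,b}''-c\CQ_{c,b}+f(b+\CQ_{c,b})-f(b)=0,\qquad \CQ_{c,0}=\iota Q_c .
\end{equation}
Thus $b+\CQ_{c,b}(x-ct-y)$ solves \eqref{gkdv}. At $(c^0,0)$ put
\[
B=\p_b\CQ_{c,b},\qquad e_1=-\CQ',\qquad e_2=\p_c\CQ_{c,b},\qquad e_3=1+B .
\]
Differentiating \eqref{profile} gives $Le_2=-\CQ$ and $LB=f'(\CQ)$. Hence
\begin{equation}\label{alg}
Ae_1=Ae_3=0,\qquad Ae_2=e_1,\qquad \la e_i,Z\ra=0\quad(i=1,2,3),\qquad \la e_2,\C Q\ra\neq0 .
\end{equation}
The last relation holds because $\|Q_c\|_{L^2}$ is a multiple of a nonzero power of $c$. The function $e_1$ is odd, $e_2$ is even, and $e_1,e_2,B$ decay. So we can choose $\psi^1,\psi^2,\psi^3\in C_c^\infty$ with
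\[
\la e_i,\psi^l\ra=\delta_{il},\qquad \int\psi^3=1 .
\]

\subsection{The unstable coordinates}
For $y_1<\dots<y_N$ put
\[
\gamma_y=\sum_{j<N}e^{-\nu(y_{j+1}-y_j)},\qquad \ell_yw=\big(\la w,Z_j(\cdot-y_j)\ra\big)_{j=1}^N .
\]

\begin{lemma}\label{L:geom}
If $\gamma_y$ is small, then for all $u\in L^q$,
\[
|\ell_y(u-R_y)|\lesssim\dist(u)+\|u-R_y\|_{L^q}^2+\gamma_y^2 .
\]
\end{lemma}

\begin{proof}
Replacing $u$ by a nearly closest point of $\CM_N$, we may assume $u\in\CM_N$. We may also assume that $\|u-R_y\|_{L^q}$ is small.

Then, after relabeling, $u$ and $R_y$ have the same signs and nearby parameters. Indeed, consider sequences with $\gamma_y\to0$ and $\|u-R_y\|_{L^q}\to0$. The profile $Q_c(\cdot-y')$ tends weakly to $0$ in $L^q$ as $|\log c|+|y'|\to\infty$. So, along a subsequence, for each $j$ some wave of $u$ has bounded parameters relative to $y_j$. As there are only $N$ waves, there is exactly one for each $j$, and its weak limit is $\CQ^j$.

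Let $\beta\in\R^{2N}$ be the difference of the parameters. Then
\[
u-R_y=\sum_j(\beta_j^1e_1^j+\beta_j^2e_2^j)(\cdot-y_j)+O_{L^q}(|\beta|^2),
\]
so $|\beta|\lesssim\|u-R_y\|_{L^q}$. By \eqref{alg}, $|\ell_y(u-R_y)|\lesssim\gamma_y|\beta|+|\beta|^2$.
\end{proof}

\subsection{An equivalent form of the equation}\label{S:eq}
Let $u$ be a solution, in the sense of Lemma \ref{L:lwp}, with $u(0)=R_y+z_0$. For time dependent parameters $(x_j,c_j,b_j)$ put
\[
U_j=\CQ^j_{c_j,b_j}(\cdot-x_j),\qquad z=u-\sum_jU_j,\qquad \ep_j=u-U_j-b_j ,
\]
\[
\pi_j=\big(\la\ep_j,\psi_j^l(\cdot-x_j)\ra\big)_{l=1}^3,\qquad a_j=\la\ep_j,Z_j(\cdot-x_j)\ra .
\]
We define the parameters by the ordinary differential equations
\begin{equation}\label{ode}
\mu_j:=(\dot x_j-c_j,\ \dot c_j,\ \dot b_j)=\kappa\pi_j,\qquad (x_j,c_j,b_j)(0)=(y_j,c_j^0,0),
\end{equation}
where the large constant $\kappa$ is fixed in Proposition \ref{P:apriori}. The parameters are $C^1$ in time and depend continuously on the data. They exist as long as $u$ does and $(c_j,b_j)$ stays near $(c_j^0,0)$.

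In the variable $x-x_j$, omitting $j$, we have
\begin{equation}\label{eqeps}
\p_t\ep=\p_xL_{c,b}\ep+\mu^1\ep_x-\p_x\CN-G-\dot b ,
\end{equation}
where $L_{c,b}=-\p_x^2+c-f'(b+\CQ_{c,b})$ and
\begin{gather*}
G=-\mu^1\CQ_{c,b}'+\dot c\,\p_c\CQ_{c,b}+\dot b\,\p_b\CQ_{c,b},\\
\CN=f(b+\CQ_{c,b}+\ep)-f(b+\CQ_{c,b})-f'(b+\CQ_{c,b})\ep .
\end{gather*}
In the original variable, with $G_j$ centered at $x_j$, a telescoping sum gives
\begin{equation}\label{eqz}
z_t+z_{xxx}=-\p_xf(z)-\sum_j(\p_xF_j+G_j),\qquad z(0)=z_0 .
\end{equation}
Here, with $\wt\ep_j=z+\sum_{i<j}U_i-b_j=\ep_j-\sum_{i>j}U_i$,
\begin{equation}\label{defF}
\begin{split}
F_j&=f(b_j+U_j+\wt\ep_j)-f(b_j+\wt\ep_j)-f(b_j+U_j)+f(b_j)\\
&=U_j\wt\ep_j\int_0^1\!\!\int_0^1f''(b_j+rU_j+r'\wt\ep_j)\,dr\,dr' .
\end{split}
\end{equation}

\section{Linear analysis}\label{S:lin}

\subsection{Estimates for the Airy equation}
Space-time norms are taken over $I\times\R$ for a time interval $I$. Put
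\[
Y=L^\infty_tL^2_x\cap L^8_{t,x}\cap L^5_xL^{10}_t .
\]
We use the following estimates from \cite{KPV91,KPV}: $\|W(t)w_0\|_Y\lesssim\|w_0\|_{L^2}$, and
\begin{equation}\label{kpv}
\|w\|_{L^\infty_tL^2_x}+\|w_x\|_{L^\infty_xL^2_t}\lesssim\|F\|_{L^1_xL^2_t}\qquad\text{for }w=\int_0^tW(t-t')\p_xF\,dt' .
\end{equation}
Given $C^1$ paths $x_1,\dots,x_N$, put $\omega_j=\omega(x-x_j(t))$, $\Omega=\sum_j\omega_j$, and
\[
|w(t)|_j=\|\omega_jw\|_{L^2_x}+\|\omega_jw_x\|_{L^2_x},\qquad \|w\|_j=\big\||w(t)|_j\big\|_{L^2_t},\qquad \|w\|_{\loc}=\sum_j\|w\|_j .
\]

\begin{lemma}\label{L:airy}
Assume $\dot x_j\ge\sigma$ for all $j$. If $w_t+w_{xxx}=\p_xF+\p_xG+H$ with initial value $w_0$, then
\[
\|w\|_Y+\|w\|_{\loc}\lesssim\|w_0\|_{L^2}+\|F\|_{L^1_xL^2_t}+\|\Omega^{-1}G\|_{L^2_{t,x}}+\|\Omega^{-1}H\|_{L^2_{t,x}} .
\]
\end{lemma}

\begin{proof}
By linearity and density we may treat the data one at a time and assume they are smooth and compactly supported. Let $\phi\ge1$ be a primitive of $\sech(2\nu x)$, and let $\chi=\sum_j\phi(x-x_j(t))$. Then
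\[
\frac d{dt}\int\chi w^2=-3\int\chi_xw_x^2+\int(\chi_t+\chi_{xxx})w^2+2\int\chi w(\p_xF+\p_xG+H).
\]
Since $|\phi'''|\le4\nu^2\phi'$, we have $\chi_t+\chi_{xxx}\le-\frac\sigma2\chi_x$. Also $\chi_x\sim\Omega^2$. The time integrals of the terms with $G$ and $H$ are bounded by their weighted norms times $C\|w\|_{\loc}$. That of the term with $F$ is bounded by
\[
C\|F\|_{L^1_xL^2_t}\big(\|w_x\|_{L^\infty_xL^2_t}+\|\chi_xw\|_{L^2_tL^\infty_x}\big)\lesssim\|F\|_{L^1_xL^2_t}\big(\|F\|_{L^1_xL^2_t}+\|w\|_{\loc}\big).
\]
This proves the bounds on $\|w\|_{L^\infty_tL^2_x}$ and $\|w\|_{\loc}$.

For $E=L^8_{t,x}$ or $L^5_xL^{10}_t$ we use the argument of Christ and Kiselev \cite{CK}. Functions with disjoint time supports satisfy $\|\sum w_i\|_E^5\le\sum\|w_i\|_E^5$. The square of each source norm is superadditive in the time interval. So by repeated bisection $I$ splits, at generation $n$, into $2^n$ intervals, each carrying at most $2^{-n/2}$ times the norm of the source. Decompose $\{t'<t\}$ into products $I'\times I''$ of sibling intervals. The source on $I'$ produces a free wave on $I''$, whose $E$ norm is controlled by the $L^2$ bound just proved. Generation $n$ therefore contributes a factor $O(2^{n/5-n/2})$, which is summable.
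\end{proof}

For a norm $E$ put
\[
[w]_E^2=\int_\R\|\Delta_hw\|_E^2\,\frac{dh}{|h|^{1+2s}},
\]
so that $\|g\|_X\sim[g]_{L^2}$. With $S=L_x^{5(p-1)/4}L_t^{5(p-1)/2}$, define
\[
\|w\|_{\CS}=\|w\|_S+[w]_{L^5_xL^{10}_t},\qquad \|w\|_{\DD}=\|w\|_{\CS}+\|w\|_{L^{2p-2}_{t,x}}+\|w\|_{L^\infty_tL^q_x}.
\]
By H\"older's inequality,
\begin{equation}\label{holder}
\||w_1|^{p-1}w_2\|_{L^1_xL^2_t}\le\|w_1\|_S^{p-1}\|w_2\|_{L^5_xL^{10}_t}.
\end{equation}
In the next lemma $w$ is the sum of its dyadic pieces $P_Mw$ in the sense of distributions. This holds for all free waves and Duhamel integrals below.

\begin{lemma}\label{L:emb}
We have $\|w\|_{L^\infty_tX}+\|w\|_{\DD}\lesssim[w]_Y$ and $\|\Omega w_x\|_{L^2_{t,x}}\lesssim[w]_{\loc}$.
\end{lemma}

\begin{proof}
We have $P_Mw=\int M\chi(Mh)\Delta_hw\,dh$ for a Schwartz function $\chi$. Since $\sum_MM^{1+2s}|\chi(Mh)|\lesssim|h|^{-1-2s}$, it follows that $\sum_MM^{2s}\|P_Mw\|_Y^2\lesssim[w]_Y^2$. Bernstein's inequality gives $\|P_Mw\|_{L^\infty_{t,x}}\lesssim M^{1/2}\|P_Mw\|_Y$. Interpolating with $L^5_xL^{10}_t$ and with $L^8_{t,x}$, we get
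\[
\|P_Mw\|_S+\|P_Mw\|_{L^{2p-2}_{t,x}}\lesssim M^s\|P_Mw\|_Y .
\]
All exponents lie in $[2,\infty)$, so the vector-valued Littlewood--Paley inequality lets us sum in $\ell^2$. Together with $X\subset L^q$, this proves the first bound.

For the second, take $\chi\in C_c^\infty(-1,1)$ with integral $1$ and use
\[
w_x=-\int\big(\chi'(h)\Delta_hw+\chi(h)\Delta_hw_x\big)\,dh .\qedhere
\]
\end{proof}

We can now define
\begin{equation}\label{star}
\|g\|_*=\|W(t)g\|_{\DD(0,\infty)}+\sup_{I,\,y(\cdot)}\|\omega(x-y(t))\p_xW(t)g\|_{L^2(I\times\R)} .
\end{equation}
The supremum is over intervals $I\subset[0,\infty)$ and $C^1$ paths $y:I\to[0,\infty)$ with $\dot y\ge\sigma$. The two lemmas give $\|g\|_*\lesssim\|g\|_X$, and $\|W(t)g\|_*$ is nonincreasing by definition. To see that it tends to $0$, we may assume $\hat g\in C_c^\infty(\R\setminus\{0\})$. The time-integrated parts of the $\DD$ norm tend to $0$ by dominated convergence, and the $L^q$ norm does so by dispersion. For the last term in \eqref{star}, non-stationary phase shows that $\|\p_xW(t)g\|_{L^2(x>-\epsilon t)}=O(t^{-2})$ for some $\epsilon>0$, while the weight is at most $e^{-\nu\epsilon t}$ on $x\le-\epsilon t$. This proves \eqref{starprop}.

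\begin{lemma}\label{L:lwp}
For $u_0\in X$ there is a unique maximal solution, continuous in $X$, with finite $\DD$ norm on compact intervals. If its forward lifespan is finite, its $\DD$ norm on that lifespan is infinite. If $\|u\|_{\DD(0,T)}\le K$ and $m$ is admissible, the solution map into $C([0,T];X)\cap\DD$ is defined and $C^{m+1}$ on a ball about $u_0$. The radius and the bounds on the derivatives depend only on $K$ and $m$.
\end{lemma}

\begin{proof}
Expanding $\Delta_h$ of a product and using H\"older's inequality as in \eqref{holder}, we get
\[
[f^{(i)}(u)w_1\cdots w_i]_{L^1_xL^2_t}\lesssim\|u\|_{\CS}^{p-i}\prod_l\|w_l\|_{\CS}
\]
for $0\le i<p-1$, and for all $i\le p$ if $f$ is a polynomial. By Taylor's formula and Lemmas \ref{L:airy} and \ref{L:emb}, the map $u\mapsto\int_0^tW(t-t')\p_xf(u)\,dt'$ is $C^{m+1}$ from $\CS$ to $C_tX\cap\DD$. Its derivatives are bounded on bounded sets, and the first one is $O(\|u\|_\CS^{p-1})$. The contraction principle therefore applies on intervals where the free evolution is small in $\CS$.

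For disjoint $I_i\subset I$ and $r=5(p-1)/2$, Minkowski's inequality gives $\sum_i\|u\|^r_{\CS(I_i)}\lesssim\|u\|^r_{\CS(I)}$. So an interval on which $\|u\|_\DD\le K$ splits into $O_K(1)$ intervals on which $\|u\|_\CS$ is small. The remaining statements follow by iteration.
\end{proof}

We denote the flow by $\Phi_t$. By time reversibility it is a diffeomorphism between open subsets of $X$.

\subsection{The linearized flow in a weighted space}
We again consider a single wave. Let $H^r_\nu=e^{-\nu x}H^r$, with norm $\|e^{\nu x}w\|_{H^r}$.

\begin{proposition}\label{P:weighted}
Let $\zeta\in L^2(0,T;H^1_\nu)$ solve
\[
\zeta_t=A\zeta+g+\alpha_1(t)e_1+\alpha_2(t)e_2,\qquad\zeta(0)=0,
\]
with $\alpha_1,\alpha_2\in L^2(0,T)$. Then
\[
\|\zeta\|_{L^2_tH^1_\nu}\lesssim\|g\|_{L^2_tH^{-1}_\nu}+\|\la\zeta,\psi^1\ra\|_{L^2_t}+\|\la\zeta,\psi^2\ra\|_{L^2_t}+\|\la\zeta,Z\ra\|_{L^2_t}.
\]
\end{proposition}

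\begin{proof}
Write $c=c^0$ and $A=A_0-K$, where $A_0=c\p_x-\p_x^3$ and $K\phi=(f'(\CQ)\phi)'$.

{\it Step 1: the resolvent.} The symbol of $\vartheta-A_0$ is $P(k)=k^3-ck+\vartheta$, and
\begin{equation}\label{symbol}
\re P(-\nu'+i\xi)=\re\vartheta+\nu'(c-\nu'^2+3\xi^2).
\end{equation}
So $(\vartheta-A_0)^{-1}:H^{-1}_\nu\to H^1_\nu$ is holomorphic near $\{\re\vartheta\ge0\}$ and bounded on this half-plane, where it tends strongly to $0$ as $|\vartheta|\to\infty$. Since $K:H^1_\nu\to H^{-1}_\nu$ is compact, $(\vartheta-A_0)^{-1}K\to0$ in norm. By the analytic Fredholm theorem, $(\vartheta-A)^{-1}:H^{-1}_\nu\to H^1_\nu$ has finitely many poles in the half-plane, all of them eigenvalues, and is bounded away from them.

{\it Step 2: the eigenvalues.} Let $A\phi=\vartheta\phi$ with $\phi\in H^1_\nu$ and $\re\vartheta\ge0$. Then $\phi\in H^r_\nu$ for all $r$, and $K\phi$ and its derivatives are $O(\omega^2)$. By \eqref{symbol}, $P$ has no zero with $-\nu\le\re k<0$. It has an imaginary zero $i\xi$ only if $\vartheta=i\tau$ is imaginary. In that case $\tau=\xi^3+c\xi$, and this zero is unique and simple. In the inversion formula for the two-sided Laplace transform, move the contour from $\re k=-\nu$ to $\re k=\epsilon$, with $\epsilon>0$ small. This gives
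\[
\phi=\beta e^{i\xi x}+O(e^{\epsilon x})\qquad(x\to-\infty),
\]
and likewise for the derivatives, with $\beta=0$ if $\re\vartheta>0$. So for $\re\vartheta>0$ we have $\phi\in L^2$, and Lemma \ref{L:PW} applies.

Let $\vartheta=i\tau$ and $w=L\phi$. From $w'=i\tau\phi$ we find that $\frac12|w|^2-\tau\im(\phi\bar\phi')$ is constant, and it vanishes at $+\infty$. Its limit at $-\infty$ is $\big(\frac12(\xi^2+c)^2+\xi^2(\xi^2+c)\big)|\beta|^2$. So $\beta=0$, and $w$ decays exponentially at both ends.

Put $\varphi=\CQ'/\CQ$. It is bounded, $\varphi'=-\frac{p-1}{p+1}|\CQ|^{p-1}<0$, and $(c-f'(\CQ))\varphi=\varphi''+3\varphi\varphi'+\varphi^3$. Since $Lw'=i\tau w$, integration by parts gives the identity of \cite{Ma},
\[
0=\re\int(Lw')\bar w\varphi=-\frac32\int\varphi'\,|w'-\varphi w|^2 .
\]
Hence $w$ is a multiple of $\CQ$, and $i\tau w=Lw'=0$. If $\tau\ne0$, then $w=0$ and $\phi=0$. If $\tau=0$, then $w'=0$, so $w=0$ and $\phi$ is a multiple of $e_1$.

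Pairing with $\CQ$ shows that $e_2$ is not in the range of $A$. Pairing with $Z$ shows that $V$ is not in the range of $A-\lambda$. So the Riesz projection $\Pi$ for the closed right half-plane has range $\operatorname{span}\{e_1,e_2,V\}$.

{\it Step 3: conclusion.} The operator $(\vartheta-A)^{-1}(I-\Pi):H^{-1}_\nu\to H^1_\nu$ is holomorphic and bounded for $\re\vartheta\ge0$. Extend $g,\alpha_1,\alpha_2$ by zero for $t>T$, and continue $\zeta$ as a solution. By \eqref{symbol} and the energy inequality, it grows at most exponentially. The Laplace transform in $t$ and the Paley--Wiener theorem give
\[
\|(I-\Pi)\zeta\|_{L^2_tH^1_\nu}\lesssim\|g\|_{L^2_tH^{-1}_\nu}.
\]
By \eqref{alg}, the functionals $\psi^1,\psi^2,Z$ are linearly independent on the range of $\Pi$. This controls $\Pi\zeta$.
\end{proof}

\section{Construction of the center-stable manifold}\label{S:con}

\subsection{A priori estimates}
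Use the coordinates of Section \ref{S:eq} on $[0,T]$, and put $\gamma(t)=\gamma_{x(t)}$. Assume that $x_1<\dots<x_N$ and that, on $[0,T]$,
\begin{equation}\label{hyp}
\|\gamma\|_{L^2_t}+\|\gamma\|_{L^\infty_t}+\|W(t)z_0\|_{\DD}+\|\Omega\,\p_xW(t)z_0\|_{L^2_{t,x}}\le\delta .
\end{equation}
The ordering of the speeds is not used in this subsection. Define
\begin{gather*}
\Xi(T)=\delta+\|z\|_{\DD}+\sum_j\Big(\|\ep_j\|_j+\sup_{[0,T]}\big(|\dot x_j-c_j^0|+|c_j-c_j^0|+|b_j|\big)\Big),\\
d(t)=\sum_j|\ep_j(t)|_j+\|z(t)\|_{L^{2p-2}_x}^{p-1}+\gamma(t).
\end{gather*}
By Lemmas \ref{L:airy} and \ref{L:emb} applied to $u$, $\Xi(T)$ is finite. It is continuous in $T$, and $\Xi(0)\lesssim\kappa\delta$.

\begin{proposition}\label{P:apriori}
There are $\kappa\ge1$ and $\delta_1\in(0,\sigma)$ such that \eqref{hyp} and $\Xi(T)\le\delta_1$ imply
\begin{gather}
\Xi(T)+\|z-W(t)z_0\|_{L^\infty_tX}\lesssim\delta+|a(T)|,\label{main}\\
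\|\dot a_j-\lambda_ja_j\|_{L^2(0,T)}\lesssim\Xi(T)^2 .\label{eqa}
\end{gather}
Moreover, for every $I=[t_1,t_2]\subset[0,T]$ and $h\in\R$,
\begin{equation}\label{diff}
\|\Delta_h(z-W(t-t_1)z(t_1))\|_{Y(I)}\lesssim\min(|h|,1)\|d\|_{L^2(I)}+\|z\|_{S(I)}^{p-1}\|\Delta_hz\|_{L^5_xL^{10}_I}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\Xi=\Xi(T)$ and $\Theta=\delta+|a(T)|+\kappa\Xi^2$. Until $\kappa$ is fixed in Step 3, constants do not depend on it. We have $\dot x_j\ge\sigma$ and $|U_i|_j\lesssim\gamma$ for $i\ne j$. Also, using $q>2$,
\begin{equation}\label{basic}
\|\omega_j\ep_j\|_{L^2_x}\lesssim\|z\|_{L^q_x}+|b_j|+\gamma\lesssim\Xi,\qquad |\mu_j|\lesssim\kappa\|\omega_j\ep_j\|_{L^2_x},\qquad \|d\|_{L^2_t}\lesssim\Xi .
\end{equation}

{\it Step 1: the scalar equations.} Since $|\ep_j|\le|z|+C$, we have $|\CN_j|\lesssim\ep_j^2+|\ep_j||z|^{p-1}$. Hence
\begin{equation}\label{estN}
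\int\omega_j^2|\CN_j|\,dx\lesssim\|\omega_j\ep_j\|_{L^2_x}\,d\lesssim\min(\Xi,d)\,d .
\end{equation}
Pair \eqref{eqeps} with $Z$ and with $\psi^l$, and use \eqref{alg} and \eqref{ode}. This gives
\[
\dot a_j-\lambda_ja_j=O(\kappa\Xi d),\qquad \dot\pi_j+\kappa\pi_j=O(|\ep_j|_j+\kappa\Xi d).
\]
The first relation yields \eqref{eqa} once $\kappa$ is fixed. Integrating the first backward from $T$ and the second forward from $0$, we get
\begin{equation}\label{scalar}
\|a_j\|_{L^2_t}\lesssim\Theta,\qquad \|\pi_j\|_{L^2_t}\lesssim\kappa^{-1}\|\ep_j\|_j+\Theta .
\end{equation}

{\it Step 2: splitting the radiation.} By \eqref{eqz}, $z=v+\sum_j\eta_j$, where
\[
v=W(t)z_0-\int_0^tW(t-t')\p_xf(z)\,dt',\qquad \eta_j=-\int_0^tW(t-t')(\p_xF_j+G_j)\,dt' .
\]
Lemmas \ref{L:airy} and \ref{L:emb} and \eqref{holder} give $\|\Omega v_x\|_{L^2_{t,x}}\lesssim\delta+\Xi^p$. Let
\[
\bar v_j(t)=\la v(t),\psi_j^3(\cdot-x_j)\ra,\qquad \beta_j(t)=\bar v_j(t)-e^{-t}\bar v_j(0).
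\]
With $\psi=\psi^3_j(\cdot-x_j)$ we have
\[
\frac d{dt}\bar v_j=\la v_x,\dot x_j\psi-\psi''\ra+\la f(z)-f(b_j),\psi'\ra .
\]
The last term is $O(\Xi d)$, because $|f(z)-f(b_j)|\lesssim|z-b_j|(|b_j|^{p-1}+|z|^{p-1})$. By Hardy's inequality and $\int\psi=1$, we also have $\|\omega_j(v-\bar v_j)\|_{L^2_x}\lesssim\|\omega_jv_x\|_{L^2_x}$. Therefore
\begin{equation}\label{estv}
\|v-\beta_j\|_j+\|\dot\beta_j\|_{L^2_t}\lesssim\Theta,\qquad\beta_j(0)=0 .
\end{equation}

Next, \eqref{defF} gives
\[
|F_j-f'(\CQ^j(\cdot-x_j))\ep_j|\lesssim\omega_j^4\big(\Xi|\wt\ep_j|+|\ep_j-\wt\ep_j|+\wt\ep_j^{\,2}+|z|^{p-1}\big).
\]
Here $\|\omega_j^2\wt\ep_j^{\,2}\|_{L^2_x}\le\|\omega_j\wt\ep_j\|_{L^2_x}\|\omega_j\wt\ep_j\|_{L^\infty_x}\lesssim\Xi d$. We also have $|G_j|+|\p_xG_j|\lesssim\omega_j^4|\mu_j|$. With Lemma \ref{L:airy} we obtain
\begin{equation}\label{estF}
\big\|\omega_j^{-1}\big(F_j-f'(\CQ^j(\cdot-x_j))\ep_j\big)\big\|_{L^2_{t,x}}\lesssim\Theta,\qquad \|\eta_j\|_{\loc}\lesssim\kappa\|\ep_j\|_j+\Theta .
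\end{equation}

{\it Step 3: local decay.} Work in the variable $x-x_j$, and put $E_j=\|\eta_j\|_{L^2_tH^1_\nu}$. This is finite by \eqref{symbol}, since the source of $\eta_j$ is in $L^2_tH^{-1}_\nu$. Define
\[
r_j=v-\beta_j+\sum_{i\ne j}(\eta_i+U_i),\qquad \theta_j=b_j-\beta_j,\qquad \zeta_j=\eta_j+\theta_jB_j .
\]
Omitting $j$, we have $\zeta(0)=0$ and
\begin{equation}\label{split}
\ep=r+\eta-\theta=r+\zeta-\theta e_3 .
\end{equation}
Using $AB=\p_xf'(\CQ)$ and $\dot\theta-\dot b=-\dot\beta$, we compute $\zeta_t=A\zeta-\mu^1e_1-\mu^2e_2+g$, where
\[
\begin{split}
g={}&-\dot\beta B+(\dot x-c^0)\eta_x-\p_x\big(f'(\CQ)r\big)-\p_x\big(F-f'(\CQ)\ep\big)\\
&-\big(G-\mu^1e_1-\mu^2e_2-\mu^3B\big).
\end{split}
\]
The last bracket is $O(\Xi|\mu|\omega^4)$. So $\|g\|_{L^2_tH^{-1}_\nu}\lesssim\|r_j\|_j+\Xi E_j+\Theta$, by \eqref{estv} and \eqref{estF}. From \eqref{split},
\[
\la\zeta,\psi^l\ra=\pi^l-\la r,\psi^l\ra\ \ (l=1,2),\qquad \la\zeta,Z\ra=a-\la r,Z\ra,\qquad \theta=\la r+\zeta,\psi^3\ra-\pi^3 .
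\]
Proposition \ref{P:weighted} and \eqref{scalar} now bound $\zeta$, then $\theta$, and then $\eta$ and $\ep$:
\[
E_j+\|\ep_j\|_j\lesssim\|r_j\|_j+\Xi E_j+\kappa^{-1}\|\ep_j\|_j+\Theta .
\]
Fix $\kappa$ large and take $\delta_1$ small, so that the two middle terms are absorbed.

It remains to bound $r_j$. For $i<j$ we have $\omega_j\le e^{\nu(x-x_j)}\le\delta e^{\nu(x-x_i)}$, so $\|\eta_i\|_j\lesssim\delta E_i$. For $i>j$ we use \eqref{estF}. Thus
\[
E_j+\|\ep_j\|_j\lesssim\Theta+\delta\sum_{i<j}E_i+\sum_{i>j}\|\ep_i\|_i .
\]
Descending induction on $j$ gives $E_j+\|\ep_j\|_j\lesssim\Theta+\delta\sum_iE_i$. Hence
\begin{equation}\label{estd}
\sum_j\|\ep_j\|_j+\|d\|_{L^2_t}\lesssim\Theta .
\end{equation}

{\it Step 4: the critical norms.} By \eqref{defF}, $|F_j|\lesssim\omega_j^4(|\wt\ep_j|+|z|^{p-1})$. So $F_j/\omega_j$ and $G_j/\omega_j$ are $O(d)$ in $L^2_x$. For $|h|\ge1$, estimate \eqref{diff} follows from Lemma \ref{L:airy}, \eqref{holder} and the translation invariance of $Y$.

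For $|h|\le1$ put $z_h=|z|+|z(\cdot+h)|$. As a function of $(U_j,\wt\ep_j)$, the expression \eqref{defF} has partial derivatives bounded by $C|\wt\ep_j|(1+|\wt\ep_j|^{p-2})$ and $C|U_j|(1+|\wt\ep_j|^{p-2})$. Since $z_h^{p-2}\le1+z_h^{p-1}$, we get
\[
|\Delta_hF_j|\lesssim\omega_j^4\big(|\Delta_h\wt\ep_j|+|h||\wt\ep_j|+|h|z_h^{p-1}\big)+z_h^{p-1}|\Delta_hz| .
\]
Split $\Delta_hF_j$ into two parts bounded by the two terms on the right. The first part and $\Delta_hG_j$, divided by $\omega_j$, are $O(|h|d)$ in $L^2_x$. The second part and $\Delta_hf(z)$ are estimated by \eqref{holder}. Lemma \ref{L:airy} gives \eqref{diff}.

Since $0<s<1$, integration in $h$, Lemma \ref{L:emb} and \eqref{estd} yield
\begin{equation}\label{estz}
\|z\|_{\DD}+\|z-W(t)z_0\|_{L^\infty_tX}\lesssim\Theta .
\end{equation}

{\it Step 5: the parameters.} By \eqref{ode} and $\int\psi^3=1$,
\begin{equation}\label{eqb}
\dot b_j+\kappa b_j=O(\|z\|_{L^q_x}+\gamma).
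\end{equation}
So $|b_j|\lesssim\Theta$, and \eqref{basic} gives $\|\omega_j\ep_j\|_{L^2_x}+|\mu_j|\lesssim\Theta$.

To control $c_j$, pair \eqref{eqeps} with $\CQ_{c,b}$. The linear term disappears because $L_{c,b}\CQ_{c,b}'=0$. By \eqref{estN},
\[
\frac d{dt}\la\ep,\CQ_{c,b}\ra+\mathcal A\dot c+\mathcal B\dot b=O(d^2),\qquad \mathcal A=\la\p_c\CQ_{c,b},\CQ_{c,b}\ra,\quad \mathcal B=\la1+\p_b\CQ_{c,b},\CQ_{c,b}\ra .
\]
By \eqref{alg}, $\mathcal A\ne0$ near $(c^0,0)$. Let $J(c,b)$ be the first integral of $dc/db=-\mathcal B/\mathcal A$ with $J(c,0)=c$. It is $C^2$ and satisfies $\mathcal AJ_b=\mathcal BJ_c$. Hence
\begin{equation}\label{adiabatic}
\frac d{dt}\Big(J(c,b)+\frac{J_c}{\mathcal A}\la\ep,\CQ_{c,b}\ra\Big)=O(d^2).
\end{equation}
This gives $|c_j-c_j^0|\lesssim\Theta$, and then $|\dot x_j-c_j^0|\lesssim\Theta$. With \eqref{estd} and \eqref{estz} we have $\Xi\lesssim\delta+|a(T)|+\Xi^2$, and \eqref{main} follows.
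\end{proof}

We record three consequences, valid under the same hypotheses.

First, the $h$ for which $\Delta_hz\in L^5_xL^{10}_t$ form a subgroup of $\R$ of full measure, hence all of $\R$. So the last term in \eqref{diff} can be absorbed:
\begin{equation}\label{persist}
\|\Delta_hz\|_Y\lesssim\|\Delta_hz_0\|_{L^2}+\min(|h|,1).
\end{equation}
We shall use this with the elementary equivalence
\begin{equation}\label{H1}
\|w\|_{H^1}\sim\sup_{h\neq0}\frac{\|\Delta_hw\|_{L^2}}{\min(|h|,1)},\qquad w\in L^q .
\end{equation}

Second, $\|u-R_{x(t)}\|_{L^q}\lesssim\Xi$. Also $b+\CQ_{c,b}=\CQ+(c-c^0)e_2+be_3+O(\Xi^2)$, so \eqref{alg} gives
\begin{equation}\label{aell}
a(t)=\ell_{x(t)}(u(t)-R_{x(t)})+O(\Xi(t)^2).
\end{equation}
Lemma \ref{L:geom} and \eqref{main} then imply
\begin{equation}\label{distXi}
\dist(u(t))\lesssim\Xi(t)\lesssim\delta+\dist(u(t)).
\end{equation}

Third, since \eqref{eqa} is not a pointwise bound, we smooth $a$ in time. Put
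\[
\wt a_j(t)=a_j(t)-\int_0^te^{t'-t}(\dot a_j-\lambda_ja_j)\,dt'=e^{-t}a_j(0)+(1+\lambda_j)\int_0^te^{t'-t}a_j\,dt' .
\]
This is $C^1$ in $t$ and continuous in the data. By \eqref{eqa}, $|a-\wt a|\lesssim\Xi^2$. Moreover $\frac d{dt}\wt a_j=\lambda_j\wt a_j+(1+\lambda_j)(a_j-\wt a_j)$. So, for some constant $C_1$,
\begin{equation}\label{eject}
\Xi(t)\lesssim\delta+|\wt a(t)|,\qquad\text{and}\qquad \frac d{dt}|\wt a|\ge\frac{\lambda_0}2|\wt a|\quad\text{whenever }|\wt a|\ge C_1\delta^2 .
\end{equation}

\subsection{Trapped solutions}
Let $u_0=R_y+z_0\in\CU_\delta$ with $\delta\ll\delta_1$. As long as $\Xi\le\delta_1$, the center $x_1$ and the gaps $x_{j+1}-x_j$ increase at rate at least $\sigma$. So \eqref{hyp} holds with $C\delta$ in place of $\delta$. By \eqref{distXi} we can fix $\ep_0>0$ such that, for all small $\delta$, exactly one of the following occurs.

\begin{itemize}
\item $\Xi$ reaches $\delta_1$ within the lifespan. At that time $\dist(u(t))>\ep_0$.
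\item $\Xi<\delta_1$ throughout the forward lifespan. Then $u$ is forward global by Lemma \ref{L:lwp}. Since $\wt a$ is bounded, \eqref{eject} forces $|\wt a|\lesssim\delta^2$ at all times. Hence
\begin{equation}\label{trapped}
|a(0)|\lesssim\delta^2,\qquad \Xi(\infty)+\sup_{t\ge0}\|u(t)-R_{x(t)}-W(t)z_0\|_X\lesssim\delta ,
\end{equation}
and $\dist(u(t))\le C\delta\le\ep_0/2$ for all $t\ge0$.
\end{itemize}
In the second case we call $u$ and $u_0$ \emph{trapped}. For small $\delta_0$, the set $\CW^{cs}$ is therefore the set of trapped data in $\CU_{\delta_0}$. It is relatively closed, by continuity of the flow. We abbreviate $\alpha\cdot V=\sum_j\alpha_jV_j(\cdot-y_j)$.

\begin{proposition}\label{P:exist}
If $u_0=R_y+z_0\in\CU_\delta$ and $\delta$ is small, then $u_0+\alpha\cdot V$ is trapped for some $\alpha$ with $|\alpha|\lesssim\delta$.
\end{proposition}

\begin{proof}
For the datum $u_0+\alpha\cdot V$, the vector $\wt a(0)=a(0)$ is an affine function of $\alpha$, of the form $(I+O(\delta))\alpha+O(\delta)$. So the closed ball $|\wt a(0)|\le\delta$ parametrizes data in $\CU_{C\delta}$ with $|\alpha|\lesssim\delta$.

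Suppose none of them is trapped. By \eqref{eject}, each solution reaches $|\wt a|=\delta$ at a first time, before $\Xi$ reaches $\delta_1$, and it does so transversally. The value of $\wt a$ at that time is then a continuous retraction of the ball onto its boundary. This contradicts Brouwer's theorem.
\end{proof}

\section{Smoothness of the center-stable manifold}\label{S:smooth}

Fix an admissible $m$. We choose a large time step $\tau\ge1$, then a small $\rho$, then a small $\delta$. In this section, constants that depend on $\tau$ are written $C_\tau$.

Let $u^*$ be trapped, with datum in $\CU_\delta$ and centers $x^*(t)$. Put
\[
u^*_n=u^*(n\tau),\qquad y^n=x^*(n\tau),\qquad \ell_n=\ell_{y^n}.
\]
By \eqref{starprop} and \eqref{trapped}, each $u_n^*$ is a trapped datum in $\CU_{C\delta}$ with centers $y^n$. Also $\|u^*\|_{\DD(n\tau,(n+1)\tau)}\le C_\tau$. By Lemma \ref{L:lwp}, $\Phi_\tau$ is defined on the ball of radius $1/C_\tau$ about $u_n^*$, and its derivatives of orders $1,\dots,m+1$ are bounded there by $C_\tau$. Let $M_n=D\Phi_\tau(u_n^*)$.

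\begin{lemma}\label{L:cone}
There is $K\ge1$, independent of $\tau$, such that for $\delta$ small depending on $\tau$, all $n\ge0$ and all $w\in X$,
\[
e^{\lambda_0\tau}|\ell_nw|\le|\ell_{n+1}M_nw|+\|w\|_X,\qquad \|M_nw\|_X\le K\tau\big(\|w\|_X+|\ell_{n+1}M_nw|\big).
\]
\end{lemma}

\begin{proof}
Shift time so that $n\tau$ becomes $0$. The linearized solution $w(t)$ has norm at most $C_\tau\|w\|_X$ on $[0,\tau]$. With $Z_j$ and $\CQ^j$ centered at $x_j^*(t)$,
\[
\Big(\frac d{dt}-\lambda_j\Big)\la w(t),Z_j\ra=\big\la\big(f'(u^*)-f'(\CQ^j)+c_j^0-\dot x_j^*\big)w(t),Z_j'\big\ra .
\]
We have $|f'(u^*)-f'(\CQ^j)|\lesssim|u^*-\CQ^j|+|z^*|^{p-1}$. By \eqref{trapped}, the right side is at most $C_\tau\delta\|w\|_X$ in $L^1(0,\tau)$. This gives the first inequality.

We deduce the second from the nonlinear estimate. By homogeneity assume $\|w\|_X=\delta$. Let $u$ be the solution with datum $u_n^*+w\in\CU_{C\delta}$, with initial centers $y^n$. It stays within $C_\tau\delta$ of $u^*$ on $[0,\tau]$, and
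\[
w':=u(\tau)-u^*_{n+1}=M_nw+O_X(C_\tau\delta^2).
\]
By \eqref{distXi}, $u$ satisfies $\Xi(\tau)\le C_\tau\delta$. In particular its centers at time $\tau$ are within $C_\tau\delta$ of $y^{n+1}$. Write
\[
u(\tau)-R_{x(\tau)}=w'+(u_{n+1}^*-R_{y^{n+1}})+(R_{y^{n+1}}-R_{x(\tau)}).
\]
Then \eqref{aell} and $\la e_1,Z\ra=0$ give $|a(\tau)|\le|\ell_{n+1}w'|+C\delta+C_\tau\delta^2$. We may assume $C_\tau\delta\le1$. Since $|x(\tau)-y^n-c^0\tau|\lesssim\tau\Xi(\tau)$, estimate \eqref{main} yields
\[
\|u(\tau)-R_{y^n+c^0\tau}-W(\tau)(u_n^*+w-R_{y^n})\|_X\le C\tau(\delta+|\ell_{n+1}w'|).
\]
The same bound holds for $u^*$, with $w=w'=0$. Subtracting the two gives $\|w'\|_X\le C\tau(\delta+|\ell_{n+1}w'|)$, and the second inequality follows.
\end{proof}

Let $P$ be the projection onto $\ker\ell_0$ along $\{\alpha\cdot V\}$, and put $\Gamma=4K\tau$.

\begin{lemma}\label{L:seq}
Let $\tau$ be large depending on $m$, and let $\Gamma\le\Lambda\le\Gamma^{m+1}$. If $w_{n+1}=M_nw_n+g_n$ for $0\le n<n_1$, then
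\[
\max_{n\le n_1}\Lambda^{-n}\|w_n\|_X\le C_\tau\Big(\|Pw_0\|_X+\max_{n<n_1}\Lambda^{-n}\|g_n\|_X+\Lambda^{-n_1}|\ell_{n_1}w_{n_1}|\Big).
\]
If $\Lambda\le\Gamma^m$ and $g_n=O(\Lambda^n)$ is given for all $n\ge0$, there is a unique solution $w_n=O(\Lambda^n)$ with prescribed $Pw_0$. It satisfies this estimate without the last term.
\end{lemma}

\begin{proof}
Let $\mathsf w$, $\mathsf g$ and $\mathsf a$ be the maxima of $\Lambda^{-n}\|w_n\|_X$, $\Lambda^{-n}\|g_n\|_X$ and $\Lambda^{-n}|\ell_nw_n|$. Lemma \ref{L:cone} gives
\[
\mathsf a\le Ce^{-\lambda_0\tau}(\Lambda\mathsf w+\mathsf g)+\Lambda^{-n_1}|\ell_{n_1}w_{n_1}|,\qquad \mathsf w\le\|Pw_0\|_X+\tfrac14\mathsf w+C\tau(\mathsf a+\mathsf g).
\]
The estimate follows once $C^2\tau\Gamma^{m+1}e^{-\lambda_0\tau}\le\frac14$.

For fixed $Pw_0$ and $(g_n)$, the affine map $\ell_0w_0\mapsto\ell_{n_1}w_{n_1}$ of $\R^N$ is injective by the estimate. So there is a solution with $\ell_{n_1}w_{n_1}=0$. Letting $n_1\to\infty$ along a subsequence gives existence. The estimate with $\Gamma^{m+1}$ in place of $\Lambda$ gives uniqueness.
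\end{proof}

\begin{proposition}\label{P:smooth}
For $\delta$ small depending on $m$, the trapped data in $\CU_\delta$ form a $C^m$ submanifold of codimension $N$, and the vector $\alpha=O(\delta)$ in Proposition \ref{P:exist} is unique.
\end{proposition}

\begin{proof}
{\it Step 1: the Lipschitz bound.} Let $u$ be another solution. Put $w_n=u(n\tau)-u^*_n$ and $\xi=Pw_0$. Suppose that $\|w_0\|_X\le\rho$, that $\|w_n\|_X\le\rho$ for $n<n_1$, and that $\dist(u(n_1\tau))\lesssim\delta$. Then $w_{n+1}=M_nw_n+O(C_\tau\|w_n\|_X^2)$ for $n<n_1$, and $\|w_{n_1}\|_X\le C_\tau\rho$. By Lemma \ref{L:geom},
\[
|\ell_{n_1}w_{n_1}|\lesssim\delta+\|w_{n_1}\|_X^2 .
\]
For small $\rho$ the quadratic terms can be absorbed in Lemma \ref{L:seq}, so
\begin{equation}\label{lip}
\max_{n\le n_1}\Gamma^{-n}\|w_n\|_X\le C_\tau\big(\|\xi\|_X+\delta\Gamma^{-n_1}\big).
\end{equation}

Now let $u$ be trapped, with $\|w_0\|_X\lesssim\delta$. If there is a first index $n_1$ with $\|w_{n_1}\|_X>\rho$, the last term in \eqref{lip} is absorbed because $\delta\ll\rho$. Otherwise we let $n_1\to\infty$. In both cases, for some $\rho'>0$ depending only on $\tau$ and $\rho$,
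\begin{equation}\label{lip2}
\|w_n\|_X\le C_\tau\Gamma^n\|\xi\|_X\qquad\text{whenever }\Gamma^n\|\xi\|_X\le\rho' .
\end{equation}
In particular $\xi=0$ implies $w_0=0$, which is the uniqueness of $\alpha$. Together with Proposition \ref{P:exist}, this shows that the trapped data near $u_0^*$ form a graph $u_0^*+\xi+h^{cs}(\xi)\cdot V$ over a neighborhood of $0$ in $\ker\ell_0$.

{\it Step 2: Taylor expansion.} For $1\le i\le m$ we define continuous homogeneous polynomials $w_n^i(\xi)$ of degree $i$, using Lemma \ref{L:seq} with $\Lambda=\Gamma^i$. They solve $w^i_{n+1}=M_nw_n^i+g_n^i$. For $i=1$ we take $Pw_0^1=\xi$ and $g_n^1=0$. For $i\ge2$ we take $Pw^i_0=0$, and $g_n^i$ is the part of degree $i$ of
\[
\sum_{l=2}^i\frac1{l!}D^l\Phi_\tau(u_n^*)\big(w_n^1+\dots+w_n^{i-1}\big)^{\otimes l}.
\]
Inductively, $\|w^i_n(\xi)\|_X\le C_\tau(\Gamma^n\|\xi\|_X)^i$.

Let $\xi\neq0$, and let $n_*$ be the last index with $\Gamma^{n_*}\|\xi\|_X\le\rho'$. Put $r_n^i=w_n-\sum_{l\le i}w_n^l(\xi)$. We claim that
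\[
\|r_n^i\|_X\le C_\tau(\Gamma^n\|\xi\|_X)^{i+1}\qquad(0\le n\le n_*,\ \ 0\le i\le m).
\]
For $i=0$ this is \eqref{lip2}. If it holds for $i-1$, Taylor's formula gives
\[
r^i_{n+1}=M_nr_n^i+O\big(C_\tau(\Gamma^n\|\xi\|_X)^{i+1}\big),\qquad Pr^i_0=0 .
\]
At $n=n_*$ the claimed bound holds because $\Gamma^{n_*}\|\xi\|_X>\rho'/\Gamma$. Lemma \ref{L:seq} with $\Lambda=\Gamma^{i+1}$ now proves it for all $n\le n_*$. Taking $n=0$, we see that $h^{cs}$ has a polynomial expansion of degree $m$ at $0$, with remainder $O(\|\xi\|_X^{m+1})$.

{\it Step 3: differentiability.} The same argument applies at each nearby point of the graph. The initial centers are the same, hence so is $P$, and the constants are uniform. So there are uniformly bounded polynomials $T_\xi$ of degree at most $m$ with
\[
h^{cs}(\xi+\xi')=T_\xi(\xi')+O(\|\xi'\|_X^{m+1}).
\]
The polynomials $T_{\xi+\xi'}$ and $T_\xi(\xi'+\cdot)$ then differ by $O(\|\xi'\|_X^{m+1})$ on the ball of radius $\|\xi'\|_X$. Hence
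\[
D^iT_{\xi+\xi'}(0)=D^iT_\xi(\xi')+O(\|\xi'\|_X^{m+1-i}),\qquad 0\le i\le m .
\]
Thus $\xi\mapsto D^iT_\xi(0)$ is continuous, and for $i<m$ its derivative is $D^{i+1}T_\xi(0)$. So $h^{cs}\in C^m$.
\end{proof}

We fix $\delta_0$ so that Proposition \ref{P:smooth} holds with $m=1$. Higher smoothness on all of $\CU_{\delta_0}$ will follow from scattering.

\section{Dynamics near the solitary waves}\label{S:dyn}

\subsection{Dynamics on and off the center-stable manifold}

\begin{proof}[Proof of Theorem \ref{T:main}]
{\it Part (2).} Let $u$ be trapped. Then $d\in L^2(0,\infty)$, and \eqref{diff} gives, for $t_2>t_1$,
\[
\|W(-t_2)z(t_2)-W(-t_1)z(t_1)\|_X\lesssim\|d\|_{L^2(t_1,\infty)}+\|z\|^{p-1}_{S(t_1,\infty)} .
\]
The right side tends to $0$ as $t_1\to\infty$. So $W(-t)z(t)$ converges in $X$ to some $g$, and $\|z(t)\|_{L^q}\to0$ by \eqref{starprop}. By \eqref{eqb} and \eqref{basic}, the quantities $b_j$, $\|\omega_j\ep_j\|_{L^2}$ and $\mu_j$ tend to $0$. By \eqref{adiabatic}, $c_j$ has a limit $c_j^+$, and so $\dot x_j\to c_j^+$. Finally $\CQ^j_{c_j,b_j}\to\iota_jQ_{c_j^+}$ in $H^1$. This proves \eqref{resolve}, and the stated bound follows from \eqref{trapped}.

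If $z_0\in H^1$, insert \eqref{persist} into \eqref{diff} and use \eqref{H1}. This shows that $W(-t)z(t)$ is Cauchy in $H^1$.

{\it Part (1).} We know that $\CW^{cs}$ is a $C^1$ submanifold. Let $u_0\in\CW^{cs}$ have limiting speeds $c^+$, and let $m$ be admissible. Apply Sections \ref{S:coord}--\ref{S:smooth} with $c^+$ in place of $c^0$. For small $\delta'$, the trapped data in the corresponding set $\CU'_{\delta'}$ form a $C^m$ submanifold $\Sigma$ of codimension $N$. Its solutions satisfy $\dist\le\ep_0$, with the original $\ep_0$.

By \eqref{resolve} and \eqref{starprop}, $u(t)\in\Sigma$ for some large $t$. For data near $u_0$ we have $\dist\le\ep_0$ on $[0,t]$ by continuity. Hence $\Phi_t^{-1}(\Sigma)\subset\CW^{cs}$ near $u_0$. Two $C^1$ submanifolds of the same finite codimension, one contained in the other, coincide locally. So
\begin{equation}\label{local}
\CW^{cs}=\Phi_t^{-1}(\Sigma)\quad\text{near }u_0,
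\end{equation}
and $\CW^{cs}$ is $C^m$.

{\it Part (3).} Existence and uniqueness of $\alpha$ are Propositions \ref{P:exist} and \ref{P:smooth}. Suppose $\alpha\ne0$, so that $u$ is not trapped. Compare $u$ with the trapped solution $u^*$ with datum $u_0+\alpha\cdot V$, using the $\tau$ chosen for $m=1$. Here $\xi=0$.

Let $t_1\ge0$ be the first time at which $u$ has $|\wt a|\ge\delta$. On $[0,t_1]$ we have $\dist(u(t))\lesssim\delta$. By \eqref{lip} and induction on $n$, whenever $n\tau\le t_1$ we have $\|w_n\|_X\le C_\tau\delta\le\rho$ and $|\alpha|\le C_\tau\delta\Gamma^{-n}$. Hence $t_1\lesssim\log(1/|\alpha|)$. By \eqref{eject}, $\Xi$ reaches $\delta_1$ within a further time $C\log(1/\delta)\lesssim\log(1/|\alpha|)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:one}]
For $N=1$, the set $\CU_{\delta_0}$ contains a ball in $X$ about $Q_{c^0}(\cdot-1)$. Scalings and translations preserve $\|\cdot\|_X$ and $\dist$, and they act transitively on $\CM$. This gives the statements on $\CW^{cs}$. The symmetry $(t,x)\mapsto(-t,-x)$ gives those on $\CW^{cu}$.

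By the first bound in \eqref{trapped}, the tangent spaces at $Q_{c^0}$ are the kernels of $Z$ and $Z(-\,\cdot)$. These are eigenfunctions of $A^*$ for $\lambda$ and $-\lambda$, so they are independent. Hence $\CW^c=\CW^{cs}\cap\CW^{cu}$ is a transversal intersection near $\CM$.

Since $H^1$ is dense in $X$, the intersections of these manifolds with $H^1$ are submanifolds of $H^1$ of the same codimensions. By the orbital stability proved in \cite{JLZ}, they contain the manifolds of \cite{JLZ} near $\CM$. The codimensions agree, so they coincide near $\CM$.
\end{proof}

\subsection{The global manifold}

\begin{proof}[Proof of Theorem \ref{T:global}(1)]
Fix the signs, and write $\CW^{cs}(c^0)$ for the manifold of Theorem \ref{T:main}. By \eqref{starprop}, each $c^0$ has an open neighborhood with the following property: if $u$ satisfies \eqref{resolve} with $c^+$ in this neighborhood, then $u(t)\in\CW^{cs}(c^0)$ for all large $t$. Countably many of these neighborhoods cover the set of increasing $N$-tuples of speeds.

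So $\CW_N$ is covered by countably many sets $\Phi_n^{-1}(\CW^{cs}(c^0))$, $n\in\mathbb N$, as $c^0$ and the signs vary. Each of them is an embedded submanifold of codimension $N$, and is contained in $\CW_N$ by Theorem \ref{T:main}. By \eqref{local}, any two of them passing through $u_0$ coincide near $u_0$ with the same set $\Phi_t^{-1}(\Sigma)$, if $\delta'$ is small and $t$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}(2)]
Take $c^0=c^+$. The function $\delta(t)=\|W(t)g\|_*+e^{-\nu\sigma t}$ is continuous and decreases to $0$. Let $\rho$ solve $\rho'=\frac{\lambda_0}4(\delta-\rho)$ with $\rho(0)=\delta(0)$. Then $\rho\ge\delta$, $\rho$ decreases to $0$, and $|\rho'|\le\frac{\lambda_0}4\rho$.

Fix $t_0$ large. For an integer $n>t_0$, solve \eqref{gkdv} backward from
\[
u(n)=R_y+W(n)g+\sum_j\alpha_jV_j(y_j-\cdot),\qquad |y_j-c_j^0n|\le\sigma n .
\]
Apply the coordinates of Section \ref{S:eq} to the solution $u(n-t,-x)$, listing its waves from left to right. In the original variables this defines centers $x_j(t)$, with $x_j(n)=y_j$, and a vector $\wt a(t)$, for $t\le n$. Put
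\[
\Psi(t)=\Big(\frac{\wt a(t)}{\rho(t)},\ \frac{x(t)-c^0t}{\sigma t}\Big),\qquad \mathcal K=\{a\in\R^N:|a|\le1\}\times[-1,1]^N .
\]
As in Proposition \ref{P:exist}, we parametrize $(\alpha,y)$ continuously by $\Psi(n)\in\mathcal K$. Then $|\alpha|\lesssim\rho(n)$.

Suppose $\Psi\in\mathcal K$ on $[t,n]$, where $t\ge t_0$. At each time $t'\in[t,n]$ the centers are nonnegative and the gaps are at least $\sigma t'$. So, as long as $\Xi\le\delta_1$, hypothesis \eqref{hyp} holds for the reflected solution with $\delta=C\rho(t)$. By \eqref{main}, \eqref{eject} and continuity,
\begin{equation}\label{back}
|\dot x(t)-c^0|+\|u(t)-R_{x(t)}-W(t)g\|_X+\|z\|_{\DD(t,n)}\lesssim\rho(t).
\end{equation}
In particular the solution continues backward until $\Psi$ leaves $\mathcal K$ or $t_0$ is reached.

As $t$ decreases, $\Psi$ crosses each face of $\mathcal K$ transversally outward. On the face $|\wt a|=\rho$ this follows from \eqref{eject} and the bound on $\rho'$. On the other faces it follows from $|\dot x-c^0|<\sigma$. If every solution reached $\p\mathcal K$ at a time $t>t_0$, the exit point would define a retraction of $\mathcal K$ onto $\p\mathcal K$. So some solution $u^n$ satisfies \eqref{back} and $\Psi\in\mathcal K$ on all of $[t_0,n]$.

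On compact subintervals of $[t_0,\infty)$, the $u^n$ are bounded in $L^\infty_tX\cap\DD$, and their centers are bounded and uniformly Lipschitz. By the equation and the $L^{2p-2}_{t,x}$ bound, the $u^n$ are equicontinuous in $H^{-3}_{\loc}$. So along a subsequence the centers converge locally uniformly, and $u^n\to u$ in $L^2_{\loc}$, locally uniformly in $t$. By interpolation with $L^{2p-2}_{t,x}$, $f(u^n)\to f(u)$ in distributions.

The limit solves \eqref{gkdv}, and it lies locally in $L^\infty_tX\cap\DD$ by Fatou's lemma. By Duhamel's formula it is a solution in the sense of Lemma \ref{L:lwp}. The first two bounds in \eqref{back} pass to the limit and give \eqref{resolve}. If $g\in H^1$, then \eqref{persist} and \eqref{H1} bound $u^n$ uniformly in $H^1$, so $u(t)\in H^1$.
\end{proof}

\end{document}
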